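\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}

\newcommand{\mb}[1]{\boldsymbol{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\Dec}{\mathsf{Dec}}
\newcommand{\nrm}[1]{\left\Vert #1\right\Vert}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Quantum Decoupling with Order-Optimal Seed Length\\ from Nested Unitary Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper addresses the number of random bits needed to decouple part of a quantum system from an arbitrary reference. If $n$ qubits have conditional min-entropy $k$, a unitary $2$-design decouples about $(n+k)/2$ of them, using a seed whose length is linear in $n$. Whether a short seed can do the same has been open, even for non-explicit constructions. We show that any fixed fraction, less than one, of the optimal number of qubits can be decoupled with error $\varepsilon$ from a seed of $\mathsf{O}(\log\frac1\varepsilon)$ bits. This length does not depend on the size of the input, the output, or the reference, and it matches the known lower bound up to a constant factor. All but $\mathsf{O}(\log\frac1\varepsilon)$ of the optimal number of qubits can be decoupled from a seed of $\mathsf{O}(\log n\cdot\log\frac{\log n}{\varepsilon})$ bits. The unitaries are explicit and have circuits of polynomial size. They have a nested form: an inner map concentrates entropy in a small register, and an outer map decouples that register with a seed drawn from the remaining qubits. We also describe consequences for state merging, uncertainty relations, and highly entangled subspaces.
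\end{abstract}

\section{Introduction}\label{sec:intro}

The subject of this paper is the following problem. A register $A$ of $n$ qubits is in an unknown joint state $\mb\rho$ with a reference system $R$ to which we have no access. We draw a uniformly random \emph{seed} $s\in\{0,1\}^d$, apply a unitary $\mb U_s$ to $A$, and retain only the first $m$ qubits. The resulting state is
\begin{equation}\label{eq:model}
\mc A_s(\mb\rho)=\tr_{m+1,\dots,n}\left(\mb U_s\mb\rho\,\mb U_s^{*}\right).
\end{equation}
We would like the retained qubits to be nearly maximally mixed and independent of $R$, even for an observer who knows $s$. This task, called \emph{decoupling}, is the fully quantum form of randomness extraction. Many coding theorems of quantum information theory are derived from it (see, e.g., \cite{HOW}, \cite{ADHW}, and \cite{DBWR}). The largest achievable $m$ is well understood. In contrast, the known upper bounds on the seed length $d$ are in general linear in the number of qubits, whereas the known lower bound is only $\log\frac1\varepsilon$ for error $\varepsilon$ \cite{BFW,BFSS}.

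We show that the lower bound gives the correct order for every fixed fraction of the optimal $m$. The design loosely parallels the nesting principle that Bahmani and Romberg \cite{BR} used for sparse and low-rank matrices. They measure a matrix $\mb X$ through $\mc W(\mb\varPsi\mb X)$. The inner map $\mb\varPsi$ shrinks the ambient dimension while keeping the rank low, so the outer map $\mc W$ pays only for the reduced dimension, and the two maps can be analyzed separately. In our problem a bound on the conditional min-entropy plays the role of low rank. We construct an inner map that transfers such a bound to a small register using only $\mathsf O(\log\frac1\varepsilon)$ random bits. Unlike a compressive measurement, a unitary inner map leaves some qubits behind. These qubits still carry entropy, and we use them to generate the seed of the outer map. Repeated nesting then removes the dependence of the seed on the dimensions.

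\subsection{Notation}

Bold letters denote matrices and vectors, and plain capital letters such as $A$, $D$, and $R$ denote finite-dimensional registers. A \emph{state} is a positive semidefinite matrix of unit trace. The partial trace over $D$ is $\tr_D$, and the marginal of $\mb\rho$ on $R$ is $\mb\rho_R$. The maximally mixed state is written as $\mb\pi_D$ on a register $D$ and as $\mb\pi_m$ on $m$ qubits. An operator on some of the registers acts as the identity on the others. The standard basis vectors are $\mb e_a$, the adjoint of $\mb M$ is $\mb M^*$, and $\preccurlyeq$ is the semidefinite order. Negative powers of a positive semidefinite matrix are taken on its support. We write $\nrm{\cdot}_F$ and $\nrm{\cdot}_*$ for the Frobenius norm and the nuclear (i.e., trace) norm, and $\E_s$ for the average over a uniformly random $s$. Logarithms are in base two. The symbols $\vee$ and $\wedge$ stand for maximum and minimum. Both $f\lesssim g$ and $f=\mathsf O(g)$ mean that $f\le cg$ for an absolute constant $c$.

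\subsection{Problem setup}\label{sub:setup}

Suppose that $A$ has $n$ qubits. We say that a state $\mb\rho$ on $AR$ has \emph{gap at least $g$} (for $A$ given $R$) if
\begin{equation}\label{eq:gap}
\mb\rho\preccurlyeq 2^{\,n-g}\,\mb I_A\otimes\mb\sigma\qquad\text{for some state }\mb\sigma\text{ on }R .
\end{equation}
The largest such $g$ is $n+H_{\min}(A|R)$, where $H_{\min}$ is the conditional min-entropy. It ranges from $0$, for a maximally entangled state, to $2n$, for a state that is already decoupled. If $\mb\rho$ is pure and its coefficient matrix has rank $r$, then the gap is at least $\log(2^n/r)$. In this sense (\ref{eq:gap}) generalizes a low-rank assumption. Two properties follow directly from (\ref{eq:gap}).
\begin{itemize}
\item[(G1)] Unitaries on $A$ do not change the gap.
\item[(G2)] If $A=DF$, where $D$ has $\ell$ qubits, then the gap for $F$ given $DR$ is at least $g-2\ell$. Indeed, the right-hand side of (\ref{eq:gap}) equals $2^{(n-\ell)-(g-2\ell)}\mb I_F\otimes(\mb\pi_D\otimes\mb\sigma)$.
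\end{itemize}

Let $d$, $m$, and $g\ge 2m$ be nonnegative integers. A \emph{$(d,m,g,\varepsilon)$-decoupler} assigns to every $n\ge g/2$ a family $\{\mb U_s\}_{s\in\{0,1\}^d}$ of unitaries on $n$ qubits such that
\begin{equation}\label{eq:goal}
\E_s\nrm{\mc A_s(\mb\rho)-\mb\pi_m\otimes\mb\rho_R}_*\le\varepsilon
\end{equation}
for every register $R$ and every state $\mb\rho$ on $AR$ with gap at least $g$. The dimension of $R$ is unrestricted, and one family must serve all of these states.

We call a family \emph{explicit} if a deterministic algorithm, running in time polynomial in $n+d$, outputs a circuit for the controlled unitary $\sum_s\mb e_s\mb e_s^*\otimes\mb U_s$. Each gate acts on a bounded number of qubits. Work qubits must be returned to their initial state, so they cannot serve as a source of randomness. We write $\Dec(d,m,g,\varepsilon)$ for the assertion that an explicit $(d,m,g,\varepsilon)$-decoupler exists. The assertion remains true if $d$, $g$, or $\varepsilon$ is increased, or if $m$ is decreased.

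\subsection{Contributions}

\begin{itemize}
\item \textbf{Seed length of optimal order:}

For every fixed $\gamma\in(0,\frac12]$ we construct explicit unitaries with the following property.
\begin{quote}
\textit{A seed of $d\le C_\gamma\log\frac1\varepsilon$ bits suffices to decouple
\[
m=\left\lfloor(1-\gamma)\frac{n+k}{2}\right\rfloor
\]
qubits with error $\varepsilon$ from every state with $H_{\min}(A|R)\ge k$, provided that $\gamma(n+k)$ exceeds a constant multiple of $\log\frac1\varepsilon$.}
\end{quote}
For $k\le n-1$, every family has $d\ge\log\frac1\varepsilon$ and $m\le\lceil\frac{n+k}2\rceil$. Thus the seed length is optimal up to the factor $C_\gamma$. For fixed $\gamma$ and $\varepsilon$ the number of unitaries is a constant.

\item \textbf{Output length with only an additive loss:}

The same construction covers the whole range of rates. At the far end it gives the following.
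\begin{quote}
\textit{A seed of $\mathsf O\big(\log n\cdot\log\frac{\log n}{\varepsilon}\big)$ bits suffices to decouple $\frac{n+k}2-\mathsf O(\log\frac1\varepsilon)$ qubits.}
\end{quote}
We do not know whether $\mathsf O(\log\frac1\varepsilon)$ bits are enough in this regime as well.
\end{itemize}

For comparison, a nontrivial classical extractor for $n$-bit sources of min-entropy $k$ needs a seed of at least $\log(n-k)+2\log\frac1\varepsilon-\mathsf O(1)$ bits, even without side information \cite{NZ,RT}. The first result shows that the term $\log(n-k)$ has no counterpart in decoupling.

\subsection{Related work}

The one-shot decoupling theorem \cite{DBWR} shows that any unitary $2$-design achieves $m=\frac{n+k}2-\log\frac1\varepsilon$, and such a design can be sampled with $5n$ bits \cite{CLLW}. The design can be replaced by an approximate design \cite{SDTR}, a random circuit \cite{BF}, or a product of random diagonal unitaries \cite{NHMW}. These substitutes simplify the circuits, but they do not give a sublinear seed. Recent cryptographic applications of quantum extractors \cite{BZ,Batra} also rely on $2$-designs.

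The works closest to ours are \cite{BFW} and \cite{BFSS}, which study the seed length directly. Berta, Fawzi, and Wehner \cite{BFW} consider the weaker task in which the output is measured. They prove the lower bound $\log\frac1\varepsilon$ and a non-explicit upper bound of order $m+\log\frac n\varepsilon$. Berta, Fawzi, Scholz, and Szehr \cite{BFSS} show that $\mathsf O(\log\frac1\varepsilon)$ bits suffice, non-explicitly, when \emph{there is no reference system}. They also show that the spectral criterion behind the usual decoupling theorems forces a long seed. The existence of decouplers with a short seed was left open. A net argument does not resolve it, because the dimension of $R$ is unbounded. To our knowledge, every previous bound that allows an arbitrary reference grows at least linearly in $m\wedge(n-k)$.

Short seeds are known in two special settings. For classical sources with quantum side information, Trevisan's extractor has a polylogarithmic seed \cite{DPVR}, and Cheng and Wu \cite{CW} obtain a seed of $\mathsf O(\log\frac n\varepsilon)$ bits with linear output at constant entropy rate. For a measured output and no reference, Fawzi, Hayden, and Sen \cite{FHS}, building on Indyk \cite{Indyk}, extract a constant fraction of $n$ explicitly with $\mathsf O(\log\frac n\varepsilon)$ bits.

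Several of our tools have earlier sources. The nested architecture resembles that of \cite{BR}, though we use none of its theorems. Using the output of one extractor as the seed of another is the block-source technique of \cite{NZ,SZ}. Our recursion is modeled on Zuckerman's \cite{Zuc}, and repeated extraction of the leftover entropy is due to \cite{WZ}. Classical condensers with a seed of constant length appear in \cite{BKSSW}. The inner map applies a quantum expander \cite{BST} under the control of a small register, an operation used in \cite{AHLNSV} to test entanglement. Its analysis uses the square-root measurement \cite{BK} and a case of the entropy duality in \cite{TBH}. The principle that a state can be bad for only a small share of several mutually incompatible choices is also central in \cite{Indyk,FHS}. The main new ingredient is Lemma~\ref{lem:compress}, a compression step that tolerates an arbitrary reference and whose seed is independent of all dimensions.

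\section{Main Results}\label{sec:main}

\subsection{Two-stage decoupler}\label{sub:two-stage}

The basic operation builds a new decoupler from two given ones, an \emph{outer} decoupler $\mc W$ and a \emph{supplier} $\mc S$. The output of $\mc S$ must be at least as long as the seed of $\mc W$. Split $A$ into a register $D$ of $2w$ qubits and the remainder $F$, and label the basis of $D$ by the pairs $a=(a_0,a_1)\in\mathbb F_{2^w}^2$. Let $\{\mb V_y\}_{y\in\mathbb F_{2^w}}$ be a quantum expander on $F$ (see Lemma~\ref{lem:expander}). The new decoupler has the seed $(s,s')$ and acts as follows.
\begin{enumerate}
\item Compression stage: with $s$ drawn from a fixed set of $2^u$ elements of $\mathbb F_{2^w}$, apply
\begin{equation}\label{eq:Psi}
\mb\varPsi_s=\sum_{a=(a_0,a_1)}\mb e_a\mb e_a^*\otimes\mb V_{a_0+sa_1}.
\end{equation}
\item Decoupling stage: apply $\mc S$ to $F$ with the seed $s'$, and call its output $Y$. Then apply $\mc W$ to $D$, with the leading qubits of $Y$ as its seed register, and call its output $Z$. The final output is $YZ$.
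\end{enumerate}
The size $w$ grows with the gap that $\mc W$ requires, whereas $u$ depends only on the error. The seed of $\mc W$ is not part of the new seed.

\paragraph{Role of the compression stage:}
A fixed register $D$ may be maximally entangled with $R$, in which case nothing can be decoupled from it. The unitaries (\ref{eq:Psi}) provide $2^u$ different choices of a small register. Expansion prevents these choices from failing together unless $A$ as a whole has a small gap. Consequently, the state can be modified by about $2^{-u/2}$ on average so that $D$ has a gap proportional to its size. This modification is where the argument departs from the spectral analysis.

\paragraph{Repeated nesting:}
We nest in three ways. First, we recurse on the supplier. This keeps the required gap proportional to the output, but each level adds its own compression seed. Second, we recurse on the outer decoupler. Now the compression seeds of the inner levels are themselves generated from the state, so the total seed is $\mathsf O(\log\frac1\varepsilon)$, but the required gap is polynomially too large. Third, we let the second construction supply the seed of the first. That seed is so short that the polynomial loss becomes negligible.

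\subsection{Accuracy of the decoupler and the upper bound}

Our main theorem expresses the seed length in terms of the \emph{entropy loss} $L=g-2m$.

\begin{thm}[upper bound]\label{thm:upper}
There is an absolute constant $C$ with the following property. Let $\varepsilon\in(0,\frac12]$, let $m\ge1$ and $L\ge C\log\frac1\varepsilon$ be integers, and put $J=\log(2+\frac mL)$. Then there is an explicit $(d,m,2m+L,\varepsilon)$-decoupler with
\[
d\le C\,J\log\frac J\varepsilon .
\]
\end{thm}

The proof is given in the appendix. The choice $L=\lceil C\log\frac1\varepsilon\rceil$ yields the second result stated in the introduction. The first result corresponds to a loss proportional to $m$.

\begin{cor}\label{cor:optimal}
For every $\gamma\in(0,\frac12]$ there is a constant $C_\gamma$ such that the following holds. Let $\varepsilon\in(0,\frac12]$ and $k\in[-n,n]$ satisfy $\gamma(n+k)\ge C\log\frac1\varepsilon+1$, and let $m=\lfloor(1-\gamma)\frac{n+k}2\rfloor$. Then an explicit family with $d\le C_\gamma\log\frac1\varepsilon$ satisfies (\ref{eq:goal}) for all states with $H_{\min}(A|R)\ge k$.
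\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:upper} with $L=\lfloor\gamma(n+k)\rfloor$. We have $2m+L\le n+k$ and $m/L\le1/\gamma$. Hence $J\le\log(2+\frac1\gamma)$.
\end{proof}

\paragraph{Smooth entropies and constants:}
If $\mb\rho$ is within $\delta$ in nuclear norm of a state with gap at least $2m+L$, then (\ref{eq:goal}) holds with $\varepsilon+2\delta$ by the triangle inequality. The results therefore extend to the smooth min-entropy. We have not optimized the constant $C$, and the value that the proof gives is large.

\subsection{The lower bound}

The following limits are known in essence \cite{BFW,BFSS,DBWR}. We state them in our notation and include the short proof in the appendix.

\begin{thm}[lower bound]\label{thm:lower}
Let $m\ge1$, $0\le g\le2n-1$, and $\varepsilon\le1$. If $2^d$ unitaries on $n$ qubits satisfy (\ref{eq:goal}) for all states with gap at least $g$, then
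\[
d\ge\log\frac1\varepsilon\qquad\text{and}\qquad m\le\left\lceil\frac g2\right\rceil .
\]
\end{thm}

The theorem applies to all families, explicit or not. Together with Corollary~\ref{cor:optimal}, it determines the seed length of decoupling up to a constant factor at every fixed fraction, less than one, of the optimal rate.

\section{Applications and Extensions}

\subsection{State merging with a fixed list of encoders}

Suppose that a sender holds $A$, a receiver holds $B$, and the joint state of $ABR$ is pure with $H_{\min}(A|R)\ge k$. In coherent state merging \cite{ADHW} the sender applies a unitary, keeps $m$ qubits, and transmits the other $n-m$. If (\ref{eq:goal}) holds, then by Uhlmann's theorem the receiver can reconstruct the sender's share of the state and also establish $m$ maximally entangled pairs with the sender. The average (square-root) fidelity is at least $1-\varepsilon/2$.

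For fixed $\gamma$, Corollary~\ref{cor:optimal} therefore gives an explicit list of $\mathrm{poly}(1/\varepsilon)$ encoders that serves all such states. The protocol transmits at most $\frac{n-k}2+\gamma\frac{n+k}2+1$ qubits and uses at most $C_\gamma\log\frac1\varepsilon$ shared random bits. The decoder depends on the state, and we make no claim about its efficiency.

\subsection{Uncertainty relations}

Measuring the output of a decoupler gives a quantum-to-classical extractor in the sense of \cite{BFW}. Such extractors can have up to about $n+k$ output bits. Corollary~\ref{cor:optimal} attains nearly half of this length with a seed of optimal order. Without a reference the factor of two can be recovered, by iterating as in \cite{Indyk,FHS}.

\begin{cor}\label{cor:UR}
Let $\gamma,\varepsilon\in(0,\frac12]$ and $j=\lceil3\log\frac1\gamma\rceil$. Suppose that $\gamma n\ge C'\log\frac j\varepsilon$ for a sufficiently large absolute constant $C'$. There are an integer $m\ge(1-\gamma)n$ and an explicit family with $d\lesssim j\log\frac j\varepsilon$ such that, for every state $\mb\rho$ on $n$ qubits, the distribution $\mb p_s$ obtained by measuring the first $m$ qubits of $\mb U_s\mb\rho\,\mb U_s^*$ obeys
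\[
\E_s\nrm{\mb p_s-2^{-m}\mb 1}_1\le\varepsilon .
\]
\end{cor}

\begin{proof}
With a trivial reference, every state on $n'$ qubits has gap at least $n'$. As long as $n'>\gamma n$ qubits are unmeasured, apply Theorem~\ref{thm:upper} to them with a fresh seed, output length $m'=\lfloor n'/3\rfloor\ge n'/4$, loss $n'-2m'$, and error $\varepsilon/j$. Then measure the output. There are at most $j$ rounds, and each has $J\le\log3$. The guarantee of each round holds conditionally on the earlier seeds and outcomes, so the errors add. The unitaries do not depend on the outcomes, so all measurements can be deferred to the end.
\end{proof}

By continuity of the Shannon entropy, the average entropy of the outcomes is at least $(1-\frac\varepsilon2)(1-\gamma)n-1$. For fixed $\gamma$ and $\varepsilon$ the number of bases is independent of $n$. The explicit construction of \cite{FHS} needs $\mathrm{poly}(n)$ bases.

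\subsection{Subspaces of matrices with a flat spectrum}

Take the family of Corollary~\ref{cor:optimal} with $k=0$, and consider the isometry $\mb x\mapsto2^{-d/2}\sum_s(\mb U_s\mb x)\otimes\mb e_s$. Reshape the image of a unit vector $\mb x$ into a $2^m\times2^{n+d-m}$ matrix $\mb X$. Then $\mb X\mb X^*=\E_s\,\mc A_s(\mb x\mb x^*)$, and therefore
\[
\nrm{\mb X\mb X^*-\mb\pi_m}_*\le\varepsilon,\qquad m=\left\lfloor(1-\gamma)\frac n2\right\rfloor .
\]
We obtain an explicit subspace in which every state is nearly maximally entangled. Its relative dimension $2^{-d}$ is bounded below in terms of $\gamma$ and $\varepsilon$ only. Subspaces of this kind are obtained by a random choice in \cite{HLW}.

\begin{thebibliography}{99}\small

\bibitem{ADHW} A.~Abeyesinghe, I.~Devetak, P.~Hayden, and A.~Winter. The mother of all protocols: restructuring quantum information's family tree. \emph{Proc. R. Soc. A}, 465, 2009.

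\bibitem{AHLNSV} D.~Aharonov, A.~W. Harrow, Z.~Landau, D.~Nagaj, M.~Szegedy, and U.~Vazirani. Local tests of global entanglement and a counterexample to the generalized area law. In \emph{Proc. FOCS}, 2014.

\bibitem{BR} S.~Bahmani and J.~Romberg. Near-optimal estimation of simultaneously sparse and low-rank matrices from nested linear measurements. arXiv:1506.08159, 2015.

\bibitem{BKSSW} B.~Barak, G.~Kindler, R.~Shaltiel, B.~Sudakov, and A.~Wigderson. Simulating independence: new constructions of condensers, Ramsey graphs, dispersers, and extractors. \emph{J. ACM}, 57, 2010.

\bibitem{BK} H.~Barnum and E.~Knill. Reversing quantum dynamics with near-optimal quantum and classical fidelity. \emph{J. Math. Phys.}, 43, 2002.

\bibitem{Batra} R.~Batra. $\mathsf{EFI}\Leftrightarrow\mathsf{1PRS}$. arXiv:2610.18799, 2026.

\bibitem{BST} A.~Ben-Aroya, O.~Schwartz, and A.~Ta-Shma. Quantum expanders: motivation and constructions. \emph{Theory Comput.}, 6, 2010.

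\bibitem{BFSS} M.~Berta, O.~Fawzi, V.~B. Scholz, and O.~Szehr. Variations on classical and quantum extractors. In \emph{Proc. ISIT}, 2014.

\bibitem{BFW} M.~Berta, O.~Fawzi, and S.~Wehner. Quantum to classical randomness extractors. \emph{IEEE Trans. Inform. Theory}, 60, 2014. arXiv:1111.2026.

\bibitem{BZ} Z.~Brakerski and M.~Zenilman. Generic number-of-copies amplification for pseudorandom states. arXiv:2606.29325, 2026.

\bibitem{BF} W.~Brown and O.~Fawzi. Decoupling with random quantum circuits. \emph{Comm. Math. Phys.}, 340, 2015.

\bibitem{CW} K.~Cheng and R.~Wu. Matrix samplers and quantum-proof extractors: their correspondence and almost-optimal constructions. arXiv:2610.37122, 2026.

\bibitem{CLLW} R.~Cleve, D.~Leung, L.~Liu, and C.~Wang. Near-linear constructions of exact unitary 2-designs. \emph{Quantum Inf. Comput.}, 16, 2016.

\bibitem{DPVR} A.~De, C.~Portmann, T.~Vidick, and R.~Renner. Trevisan's extractor in the presence of quantum side information. \emph{SIAM J. Comput.}, 41, 2012.

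\bibitem{DBWR} F.~Dupuis, M.~Berta, J.~Wullschleger, and R.~Renner. One-shot decoupling. \emph{Comm. Math. Phys.}, 328, 2014.

\bibitem{FHS} O.~Fawzi, P.~Hayden, and P.~Sen. From low-distortion norm embeddings to explicit uncertainty relations and efficient information locking. \emph{J. ACM}, 60, 2013.

\bibitem{HLW} P.~Hayden, D.~Leung, and A.~Winter. Aspects of generic entanglement. \emph{Comm. Math. Phys.}, 265, 2006.

\bibitem{HOW} M.~Horodecki, J.~Oppenheim, and A.~Winter. Quantum state merging and negative information. \emph{Comm. Math. Phys.}, 269, 2007.

\bibitem{Indyk} P.~Indyk. Uncertainty principles, extractors, and explicit embeddings of $\ell_2$ into $\ell_1$. In \emph{Proc. STOC}, 2007.

\bibitem{NHMW} Y.~Nakata, C.~Hirche, C.~Morgan, and A.~Winter. Decoupling with random diagonal unitaries. \emph{Quantum}, 1, 2017.

\bibitem{NZ} N.~Nisan and D.~Zuckerman. Randomness is linear in space. \emph{J. Comput. System Sci.}, 52, 1996.

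\bibitem{PS} R.~T. Powers and E.~St{\o}rmer. Free states of the canonical anticommutation relations. \emph{Comm. Math. Phys.}, 16, 1970.

\bibitem{RT} J.~Radhakrishnan and A.~Ta-Shma. Bounds for dispersers, extractors, and depth-two superconcentrators. \emph{SIAM J. Discrete Math.}, 13, 2000.

\bibitem{SZ} A.~Srinivasan and D.~Zuckerman. Computing with very weak random sources. \emph{SIAM J. Comput.}, 28, 1999.

\bibitem{SDTR} O.~Szehr, F.~Dupuis, M.~Tomamichel, and R.~Renner. Decoupling with unitary approximate two-designs. \emph{New J. Phys.}, 15, 2013.

\bibitem{TBH} M.~Tomamichel, M.~Berta, and M.~Hayashi. Relating different quantum generalizations of the conditional R\'enyi entropy. \emph{J. Math. Phys.}, 55, 2014.

\bibitem{WZ} A.~Wigderson and D.~Zuckerman. Expanders that beat the eigenvalue bound: explicit construction and applications. \emph{Combinatorica}, 19, 1999.

\bibitem{Zuc} D.~Zuckerman. Randomness-optimal oblivious sampling. \emph{Random Structures Algorithms}, 11, 1997.

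\end{thebibliography}

\appendix

\section{Auxiliary tools}

Apart from standard facts about matrix norms, the proofs use only the three published results below.

For a register $F$, let $\mc T(\mb X)=\mb\pi_F\otimes\tr_F\mb X$. This map is an orthogonal projection for the Frobenius inner product. To a family $\{\mb V_y\}$ of unitaries on $F$ we associate the map $\varPhi(\mb X)=\E_y\mb V_y^*\mb X\mb V_y$, which obeys $\varPhi\mc T=\mc T\varPhi=\mc T$. We write $\nrm{\varPhi-\mc T}$ for the operator norm induced by the Frobenius norm. It is unchanged if the maps are replaced by their adjoints, or if they are tensored with the identity on another register.

\begin{thm}[quantum expanders; the zig-zag construction of \cite{BST}]\label{thm:BST}
There are absolute integer constants $b$ and $w_0$ such that, for every $n$ divisible by $b$, some explicit family of $2^{w_0}$ unitaries on $n$ qubits satisfies $\nrm{\varPhi-\mc T}\le\frac14$.
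\end{thm}

\begin{thm}[decoupling by a $2$-design \cite{DBWR,CLLW}]\label{thm:design}
For every $\ell\ge1$ there is a unitary $2$-design on $\ell$ qubits that consists of $2^{5\ell}-2^{3\ell}$ equally weighted Clifford unitaries, whose circuits can be computed from their indices in polynomial time. If $\mb U_s$ is drawn from a unitary $2$-design, $m\le\ell$, and $\mb\rho$ has gap at least $h$, then
\[
\E_s\nrm{\mc A_s(\mb\rho)-\mb\pi_m\otimes\mb\rho_R}_*\le2^{\,m-h/2}.
\]
\end{thm}

\begin{lem}[Powers--St{\o}rmer inequality \cite{PS}]\label{lem:PS}
Positive semidefinite matrices $\mb G$ and $\mb G_0$ satisfy
\[
\big\Vert\mb G^{1/2}-\mb G_0^{1/2}\big\Vert_F^2\le\nrm{\mb G-\mb G_0}_* .
\]
\end{lem}

\section{Proofs}

\subsection{Proof of the upper bound}

We first analyze the compression stage, then a single nesting, and finally the recursions. We begin by adapting Theorem~\ref{thm:BST} to arbitrary sizes and accuracies.

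\begin{lem}\label{lem:expander}
There is an absolute integer $c_0\ge1$ such that the following holds. For all $n,j\ge1$ there is an explicit family of $2^{c_0j}$ unitaries on an $n$-qubit register $F$ for which
\[
\nrm{\varPhi(\mb X)}_F^2\le\nrm{\mc T(\mb X)}_F^2+4^{-j}\nrm{\mb X}_F^2
\]
for every register $B$ and every matrix $\mb X$ on $FB$.
\end{lem}

\begin{proof}
If $n<b$, the $4^n$ Pauli matrices give $\varPhi=\mc T$. Otherwise let $n'=b\lfloor n/b\rfloor\ge n/2$. Apply the family of Theorem~\ref{thm:BST} to the first $n'$ qubits and, independently, to the last $n'$ qubits. The two sets of qubits cover $F$, so the product of the two corresponding projections is $\mc T$. All the maps involved are contractions, so the composed family has $\nrm{\varPhi-\mc T}\le\frac12$. In both cases the index can be padded to $c_0=2(b\vee w_0)$ bits.

Now compose $j$ independent copies. Since $\varPhi^j-\mc T=(\varPhi-\mc T)^j$, the resulting map is within $2^{-j}$ of $\mc T$. The claim follows because $\mc T(\mb X)$ is orthogonal to $(\varPhi^j-\mc T)(\mb X)$.
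\end{proof}

The next lemma translates the gap into a statement about the purifying system.

\begin{lem}\label{lem:dual}
Let $\mb\psi$ be a unit vector on $FBR'$, and let $\mb\tau$ be the marginal of $\mb\psi\mb\psi^*$ on $FB$. If the marginal on $FR'$ has gap at least $g$ for $F$ given $R'$, then $\Vert\mc T(\mb\tau^{1/2})\Vert_F^2\le2^{-g}$.
\end{lem}

\begin{proof}
Let $F$ have $n$ qubits. Arrange $\mb\psi$ as a matrix $\mb M$ with rows indexed by $FB$ and columns indexed by $R'$. Let $\mb M_x$ be the block of rows that belongs to the basis vector $x$ of $F$. The block matrix $\mb G=[\mb M_x^*\mb M_y]_{x,y}$ is the entrywise complex conjugate of the marginal on $FR'$. Thus $\mb G\preccurlyeq2^{n-g}\mb I\otimes\mb\sigma$ for some state $\mb\sigma$.

With $\mb Q=(\mb M^*\mb M)^{-1/2}$ we have $\mb\tau^{1/2}=\mb M\mb Q\mb M^*$. The matrix $\mb H=(\mb I\otimes\mb Q)\mb G(\mb I\otimes\mb Q)$ is positive semidefinite, and $\tr_F\mb H=\mb Q\mb M^*\mb M\mb Q\preccurlyeq\mb I$. Therefore,
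\begin{align*}
\big\Vert\mc T(\mb\tau^{1/2})\big\Vert_F^2
&=2^{-n}\sum_{x,y}\tr\left(\mb M_x\mb Q\mb M_x^*\mb M_y\mb Q\mb M_y^*\right)\\
&=2^{-n}\tr(\mb H\mb G)\le2^{-g}\tr\left(\mb H(\mb I\otimes\mb\sigma)\right)\le2^{-g}.\qedhere
\end{align*}
\end{proof}

\begin{lem}[compression]\label{lem:compress}
There is an absolute integer $K_0$ with the following property. For all integers $h,e\ge1$ one can choose $u\le K_0e$ and $\ell=2w$, with $h\le\ell<K_0(h+e)/2$, so that the following holds for every $n\ge K_0(h+e)/2$. If $\mb\rho$ has gap at least $K_0(h+e)$, then there are states $\widetilde{\mb\rho}_s$ on $DR$, each with marginal $\mb\rho_R$ and with gap at least $h$ for $D$ given $R$, such that the unitaries (\ref{eq:Psi}) satisfy
\[
\E_s\nrm{\tr_F\left(\mb\varPsi_s\mb\rho\,\mb\varPsi_s^*\right)-\widetilde{\mb\rho}_s}_*\le2^{-e}.
\]
\end{lem}

\begin{proof}
Set
\[
u=2e+6,\qquad q=2^u,\qquad\theta=2^{-h-1},\qquad j=h+2u+2,\qquad w=c_0j,\qquad\ell=2w,
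\]
and let $\{\mb V_y\}$ be the family of Lemma~\ref{lem:expander} for this $j$. Since $w\ge u$, the field contains $q$ distinct seeds. Since $j\le18(h+e)$, the constant $K_0=18(4c_0+2)$ satisfies $K_0(h+e)\ge2\ell+2j$, and the stated bounds on $u$ and $\ell$ hold.

Let $\mb\psi$ be a purification of $\mb\rho$ on $DFBR$. Put $\mb\psi_s=\mb\varPsi_s\mb\psi$, and let $\mb\tau_s$ be the marginal of $\mb\psi_s\mb\psi_s^*$ on $FB$. Define states on $DFB$ by
\[
\mb\omega_s=\mb\varPsi_s^*\left(\mb\pi_D\otimes\mb\tau_s\right)\mb\varPsi_s
=2^{-\ell}\sum_a\mb e_a\mb e_a^*\otimes\mb V_{a_0+sa_1}^*\mb\tau_s\mb V_{a_0+sa_1}.
\]

\emph{Step 1: the states $\mb\omega_s$ are nearly orthogonal.}
By (G1) and (G2), the gap for $F$ given $DR$ in the state $\mb\psi_s$ is at least $2j$. Lemma~\ref{lem:dual} with $R'=DR$, followed by Lemma~\ref{lem:expander}, gives $\Vert\varPhi(\mb\tau_s^{1/2})\Vert_F^2\le2\cdot4^{-j}$. For $s\ne t$ and a uniformly random $a$, the field elements $a_0+sa_1$ and $a_0+ta_1$ are independent and uniform. Hence
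\[
\tr\big(\mb\omega_s^{1/2}\mb\omega_t^{1/2}\big)=\tr\big(\varPhi(\mb\tau_s^{1/2})\,\varPhi(\mb\tau_t^{1/2})\big)\le2\cdot4^{-j}.
\]
Apply H\"older's inequality for Schatten norms, with exponents $4$, $2$, and $4$, to the product $\mb\omega_s^{1/4}(\mb\omega_s^{1/4}\mb\omega_t^{1/4})\mb\omega_t^{1/4}$. We obtain
\begin{equation}\label{eq:fid}
\big\Vert\mb\omega_s^{1/2}\mb\omega_t^{1/2}\big\Vert_*\le\Big(\tr\big(\mb\omega_s^{1/2}\mb\omega_t^{1/2}\big)\Big)^{1/2}\le2^{1-j}=\frac\theta{q^2}\qquad(s\ne t).
\end{equation}

\emph{Step 2: one measurement distinguishes them.}
Let $\mb\varOmega=\sum_t\mb\omega_t$ and $\mb N_t=\mb\varOmega^{-1/2}\mb\omega_t\mb\varOmega^{-1/2}$. The matrices $\mb N_t$ are positive semidefinite, and they sum to the projector onto the support of $\mb\varOmega$. In particular,
\begin{equation}\label{eq:share}
\E_s\,\mb\psi^*\mb N_s\mb\psi\le\frac1q .
\end{equation}
Consider the positive semidefinite block matrix $\mb G=[\mb\omega_s^{1/2}\mb\omega_t^{1/2}]_{s,t}$ and its block-diagonal part $\mb G_0$. The $(s,t)$ block of $\mb G^{1/2}$ is $\mb\omega_s^{1/2}\mb\varOmega^{-1/2}\mb\omega_t^{1/2}$, as can be checked by squaring. The squared Frobenius norm of this block is $\tr(\mb\omega_s\mb N_t)$. Put $\beta_s=\tr(\mb\omega_s(\mb I-\mb N_s))$. Because $\mb G_0^{1/2}$ is block diagonal, Lemma~\ref{lem:PS} and (\ref{eq:fid}) yield
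\begin{equation}\label{eq:beta}
\sum_s\beta_s=\sum_{s\ne t}\tr(\mb\omega_s\mb N_t)\le\big\Vert\mb G^{1/2}-\mb G_0^{1/2}\big\Vert_F^2\le\sum_{s\ne t}\big\Vert\mb\omega_s^{1/2}\mb\omega_t^{1/2}\big\Vert_*\le\theta .
\end{equation}

\emph{Step 3: modification of the state.}
Let $\mb T_s=\mb\varPsi_s(\mb I-\mb N_s)\mb\varPsi_s^*$ and $\mb\varTheta_s=2^{-\ell}\tr_D\mb T_s$. Then $\mb 0\preccurlyeq\mb T_s\preccurlyeq\mb I$ and $\tr(\mb\varTheta_s\mb\tau_s)=\beta_s$. Let $\mb P_s$ be the projector on $FB$ onto the eigenvectors of $\mb\varTheta_s$ with eigenvalues at most $\theta$. Define the contraction $\mb\varLambda_s=\mb P_s\mb T_s^{1/2}$ and the vector $\mb\phi_s=\mb\varLambda_s\mb\psi_s$. Using $\mb I-\mb P_s\preccurlyeq\mb\varTheta_s/\theta$, and the inequality $(1-\sqrt x)^2\le1-x$ on $[0,1]$, we get
\[
\nrm{(\mb I-\mb P_s)\mb\psi_s}_2^2\le\frac{\beta_s}\theta
\qquad\text{and}\qquad
\big\Vert(\mb I-\mb T_s^{1/2})\mb\psi_s\big\Vert_2^2\le\mb\psi^*\mb N_s\mb\psi .
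\]
By (\ref{eq:beta}) and (\ref{eq:share}), both right-hand sides have average at most $1/q$. Since $\mb I-\mb\varLambda_s=(\mb I-\mb P_s)+\mb P_s(\mb I-\mb T_s^{1/2})$, Jensen's inequality gives
\begin{equation}\label{eq:close}
\E_s\nrm{\mb\psi_s-\mb\phi_s}_2\le\frac2{\sqrt q}.
\end{equation}

\emph{Step 4: the gap of the modified state.}
Fix $s$, and let $\mb\rho'$ be the marginal of $\mb\phi_s\mb\phi_s^*$ on $DR$. The maps $\mb\varLambda_{s,a}=(\mb e_a^*\otimes\mb I)\mb\varLambda_s$ from $DFB$ to $FB$ obey
\[
\sum_a\mb\varLambda_{s,a}\mb\varLambda_{s,a}^*=\tr_D\left(\mb P_s\mb T_s\mb P_s\right)=2^\ell\mb P_s\mb\varTheta_s\mb P_s\preccurlyeq2^\ell\theta\,\mb I .
\]
Thus the block row formed by these maps has squared operator norm at most $2^\ell\theta$. Take any vector $\mb\xi=\sum_a\mb e_a\otimes\mb\xi_a$ on $DR$, and let $\mb v_a=(\mb I\otimes\mb\xi_a^*)\mb\psi_s$. This is a vector on $DFB$ with $\nrm{\mb v_a}_2^2=\mb\xi_a^*\mb\rho_R\mb\xi_a$. It follows that
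\[
\mb\xi^*\mb\rho'\mb\xi=\Big\Vert\sum_a\mb\varLambda_{s,a}\mb v_a\Big\Vert_2^2\le2^\ell\theta\sum_a\nrm{\mb v_a}_2^2=2^\ell\theta\;\mb\xi^*(\mb I\otimes\mb\rho_R)\mb\xi .
\]
Furthermore, $\mb\rho'_R\preccurlyeq\mb\rho_R$, because $\mb\varLambda_s$ is a contraction that does not act on $R$. Therefore,
\[
\widetilde{\mb\rho}_s=\mb\rho'+\mb\pi_D\otimes(\mb\rho_R-\mb\rho'_R)
\]
is a state with marginal $\mb\rho_R$. Since $2^{-2\ell}\le\theta$, it satisfies
\[
\widetilde{\mb\rho}_s\preccurlyeq(2^\ell\theta+2^{-\ell})\,\mb I\otimes\mb\rho_R\preccurlyeq2^{\ell-h}\,\mb I\otimes\mb\rho_R ,
\]
so its gap is at least $h$.

Finally, both $\nrm{\mb\psi_s\mb\psi_s^*-\mb\phi_s\mb\phi_s^*}_*$ and $\tr(\mb\rho_R-\mb\rho'_R)=1-\nrm{\mb\phi_s}_2^2$ are at most $2\nrm{\mb\psi_s-\mb\phi_s}_2$. By (\ref{eq:close}), the average distance in the statement is at most $8/\sqrt q=2^{-e}$.
\end{proof}

The remainder of the proof uses only the two rules in the next lemma, together with (G1) and (G2).

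\begin{lem}[nesting]\label{lem:nest}
There is an absolute integer $K\ge2$ such that the following hold for every integer $e\ge1$.
\begin{enumerate}
\item[(a)] $\Dec(Km,m,Km,2^{-e})$ holds for every integer $m\ge e$.
\item[(b)] Let $\mc W$ be an explicit $(d_1,m_1,g_1,\varepsilon_1)$-decoupler with $m_1\ge1$, and let $\mc S$ be an explicit $(d_2,m_2,g_2,\varepsilon_2)$-decoupler with $m_2\ge d_1$. Then
\[
\Dec\left(d_2+Ke,\ \ m_1+m_2,\ \ g_2+K(g_1+e),\ \ \varepsilon_1+\varepsilon_2+2^{-e}\right).
\]
\end{enumerate}
\end{lem}

\begin{proof}
(a) Apply Lemma~\ref{lem:compress} with $h=2m+2e+4$ and with $e+1$ in place of $e$. Then apply to $D$ an element of the design in Theorem~\ref{thm:design}. Choose this element by reducing a uniform $5\ell$-bit integer modulo the size of the design, so that each element has at most twice its uniform probability. The error is at most $2^{-e-1}+2\cdot2^{m-h/2}=2^{-e}$. The seed length $u+5\ell$ and the required gap are both $\mathsf O(m)$.

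(b) Use the construction of Section~\ref{sub:two-stage}, with the parameters that Lemma~\ref{lem:compress} provides for $h=g_1$. Suppose that $\mb\rho$ has gap at least $g_2+K_0(g_1+e)$. The registers $D$ and $F$ have at least $g_1/2$ and $g_2/2$ qubits, respectively, so both decouplers are defined.

Fix $s$ and put $\mb\rho_s=\tr_F(\mb\varPsi_s\mb\rho\,\mb\varPsi_s^*)$. By (G1) and (G2), after compression the gap for $F$ given $DR$ is at least $g_2$. We may therefore use the guarantee of $\mc S$ with $DR$ as the reference. On average over $s'$, the state of $YDR$ is then within $\varepsilon_2$ of $\mb\pi_Y\otimes\mb\rho_s$. On average over $(s,s')$, it is within $\varepsilon_2+2^{-e}$ of $\mb\pi_Y\otimes\widetilde{\mb\rho}_s$.

The remaining operations are a unitary on $YD$ and a partial trace, and they do not increase this distance. They map $\mb\pi_Y\otimes\widetilde{\mb\rho}_s$ to
\[
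\E_y\ \mb e_y\mb e_y^*\otimes\mc W_y(\widetilde{\mb\rho}_s),
\]
where $\mc W_y$ is the map (\ref{eq:model}) of $\mc W$ whose seed is the first $d_1$ bits of $y$. This matrix is block diagonal. Its distance from $\mb\pi_Y\otimes\mb\pi_{m_1}\otimes\mb\rho_R$ therefore equals
\[
\E_y\nrm{\mc W_y(\widetilde{\mb\rho}_s)-\mb\pi_{m_1}\otimes\mb\rho_R}_* ,
\]
which is at most $\varepsilon_1$, because $\widetilde{\mb\rho}_s$ has gap at least $g_1$ and marginal $\mb\rho_R$. A fixed permutation of the qubits moves $YZ$ to the front. The resulting circuit is the concatenation of the circuits for $\mb\varPsi$, $\mc S$, $\mc W$, and this permutation.
\end{proof}

We now carry out the three nestings announced in Section~\ref{sub:two-stage}.

\begin{lem}[recursion on the supplier]\label{lem:A}
There is an absolute integer $K_1$ such that, for all integers $i,e\ge1$,
\[
\Dec\left(K_1i^2e,\ 2^ie,\ K_12^ie,\ 2^{-e-i}\right).
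\]
\end{lem}

\begin{proof}
Let $f=e+(1+\lceil\log(5K)\rceil)\,i$, so that $e\le f\lesssim ie$. Define $\mu_0=K$ and $\mu_{j+1}=\mu_j+\lfloor\mu_j/K\rfloor$. We claim that for every $j\ge0$,
\begin{equation}\label{eq:chain}
\Dec\left((K^2+jK)f,\ \ \mu_jf,\ \ 2K^2\mu_jf,\ \ (2j+1)2^{-f}\right).
\end{equation}
The case $j=0$ follows from Lemma~\ref{lem:nest}(a). To pass from $j$ to $j+1$, use (\ref{eq:chain}) as the supplier. As the outer decoupler use Lemma~\ref{lem:nest}(a) with output $m_1=\lfloor\mu_j/K\rfloor f\ge f$ and error $2^{-f}$. Its seed has $Km_1\le\mu_jf$ bits, so Lemma~\ref{lem:nest}(b) applies with $f$ in place of $e$. The seed grows by $Kf$, the output by $m_1$, the gap by $K(Km_1+f)\le2K^2m_1$, and the error by $2\cdot2^{-f}$. This proves (\ref{eq:chain}).

Take the least $j$ with $\mu_jf\ge2^ie$. Since $(1+\frac1{2K})\mu_j\le\mu_{j+1}\le2\mu_j$, we have $j\le2Ki$ and $\mu_jf\le Kf\vee2^{i+1}e\lesssim2^ie$. The seed length is at most $3K^2if\lesssim i^2e$. The error is at most $5Ki\,2^{-f}\le(5K)^i2^{-f}\le2^{-e-i}$.
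\end{proof}

\begin{lem}[recursion on the outer decoupler]\label{lem:B}
There is an absolute integer $K_2$ such that, for all integers $I,e\ge1$,
\[
\Dec\left(K_2e,\ 2^Ie,\ K_2^{\,I}e,\ 2^{-e}\right).
\]
\end{lem}

\begin{proof}
Fix an absolute integer $i_0\ge2$ such that $K_1i^2+K(1+i)\le2^{i-1}$ for all $i\ge i_0$. Suppose first that $I\ge i_0$. For $i=I,I-1,\dots,i_0$ we construct a decoupler $\mc Q_i$ with seed length $2^ie$, output length $2^Ie$, and required gap $\varGamma_i=(3K)^{I-i}K_12^Ie$. Lemma~\ref{lem:A} provides $\mc Q_I$, with error $2^{-e-I}$.

Given $\mc Q_i$ with $i>i_0$, use it as the outer decoupler. Take as the supplier the decoupler of Lemma~\ref{lem:A} with output length $2^ie$. Apply Lemma~\ref{lem:nest}(b) with $e+i$ in place of $e$, and keep $2^Ie$ of the output qubits. The new seed length and required gap are at most
\[
K_1i^2e+K(e+i)\le2^{i-1}e\qquad\text{and}\qquad K_12^ie+K(\varGamma_i+e+i)\le3K\varGamma_i=\varGamma_{i-1},
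\]
where we used $e+i\le K_12^ie\le\varGamma_i$. This defines $\mc Q_{i-1}$, whose error exceeds that of $\mc Q_i$ by at most $2\cdot2^{-e-i}$.

The decoupler $\mc Q_{i_0}$ has seed length $2^{i_0}e$, required gap at most $K_1(6K)^Ie$, and error at most $3\cdot2^{-e-i_0}\le2^{-e}$. If $I<i_0$, we use the decoupler constructed for $I=i_0$. The constant $K_2=K_1(6K)^{i_0}$ covers both cases.
\end{proof}

\begin{lem}[constant rate]\label{lem:C}
There is an absolute integer $K_3\ge2$ such that $\Dec(K_3e,m,K_3m,2^{-e})$ holds for all integers $m\ge e\ge1$.
\end{lem}

\begin{proof}
Let $f=e+2$, and let $i\ge1$ be the least integer with $2^if\ge m$. Then $2^if\le6m$. Let $I\ge1$ be the least integer with $2^I\ge K_1i^2$. Take the outer decoupler from Lemma~\ref{lem:A} with parameters $(i,f)$, and the supplier from Lemma~\ref{lem:B} with parameters $(I,f)$. Lemma~\ref{lem:nest}(b), with $f$ in place of $e$, gives at least $m$ output qubits, a seed of $(K_2+K)f\lesssim e$ bits, and error at most $3\cdot2^{-f}\le2^{-e}$. Since $K_2^{\,I}\le(2K_1i^2)^{\log K_2}\lesssim2^i$, the required gap is
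\[
K_2^{\,I}f+K(K_12^if+f)\lesssim2^if\lesssim m .\qedhere
\]
\end{proof}

Lemma~\ref{lem:C} requires a gap of $K_3m$, but by (G2) it uses up at most $2m$ of that gap. Applying it repeatedly proves the theorem.

\begin{proof}[Proof of Theorem \ref{thm:upper}]
Let $e=\lceil\log\frac1\varepsilon\rceil$, and take $C$ large enough that $L\ge6K_3^2e$. Starting from $M_0=0$, define
\[
\varGamma_i=L+2M_i,\qquad\mu_i=\lfloor\varGamma_{i-1}/K_3\rfloor,\qquad m_i=\mu_i\wedge(m-M_{i-1}),\qquad M_i=M_{i-1}+m_i ,
\]
and stop at the first index $I$ with $M_I=m$. Since $\mu_i\ge\varGamma_{i-1}/(2K_3)$, for $1\le i\le I$ we have
\[
L+2m\ge\varGamma_{i-1}\ge L\left(1+\tfrac1{K_3}\right)^{i-1}\ge\frac{Li}{K_3}.
\]
Consequently, $I\lesssim J$ and $\mu_i\ge3ei$. Put $e_i=e+1+\lceil2\log i\rceil$. Then $e_i\le3ei\le\mu_i$ and $\sum_i2^{-e_i}\le\varepsilon$. Lemma~\ref{lem:C}, applied to $\mu_i$ and $e_i$, therefore gives an explicit $(K_3e_i,m_i,\varGamma_i,2^{-e_i})$-decoupler $\mc D_i$.

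Let $\mb\rho$ have gap at least $2m+L=\varGamma_I$. Apply $\mc D_I,\mc D_{I-1},\dots,\mc D_1$ in this order, with independent seeds, each to the qubits that have not yet been output. Let $Y_i$ be the output of $\mc D_i$, and let $\mb\eta_i$ be the resulting state of $Y_i\cdots Y_IR$, with $\mb\eta_{I+1}=\mb\rho_R$. Later steps do not alter $\mb\eta_i$.

Fix the seeds used before $\mc D_i$. By (G1) and (G2), the input of $\mc D_i$ has gap at least $\varGamma_I-2(m-M_i)=\varGamma_i$ given $Y_{i+1}\cdots Y_IR$. Hence
\[
\E\nrm{\mb\eta_i-\mb\pi_{m_i}\otimes\mb\eta_{i+1}}_*\le2^{-e_i}.
\]
Summing over $i$ with the triangle inequality gives $\E\nrm{\mb\eta_1-\mb\pi_m\otimes\mb\rho_R}_*\le\varepsilon$. The total seed length is
\[
K_3\sum_{i=1}^Ie_i\lesssim I(e+\log I)\lesssim J\log\frac J\varepsilon .
\]

It remains to check explicitness. Each nesting uses one copy of each of its two constituents, so circuit sizes add. Unrolling the construction gives polylogarithmically many (in $n$) maps of the form (\ref{eq:Psi}), controlled design elements, and permutations of qubits. Each of them has a circuit of polynomial size, in which the field arithmetic and the index computations are performed reversibly and then undone.
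\end{proof}

\subsection{Proof of the lower bound}

For each of the two bounds we exhibit one admissible state on which the family fails unless the bound holds.

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Fix a seed $s_0$, let $R$ be trivial, and let $\mb\rho=\mb U_{s_0}^*(\mb e_0\mb e_0^*\otimes\mb\pi_{n-1})\mb U_{s_0}$, where $\mb e_0$ is a basis vector of the first qubit. This state has gap $2n-1\ge g$, and $\nrm{\mc A_{s_0}(\mb\rho)-\mb\pi_m}_*=1$. Therefore, (\ref{eq:goal}) implies that $2^{-d}\le\varepsilon$.

Next let $p=\lceil g/2\rceil\le n$. Let $\mb\rho$ be maximally mixed on $p$ qubits of $A$, and let the other $n-p$ qubits be maximally entangled with a reference of $n-p$ qubits. Then $\mb\rho\preccurlyeq2^{n-2p}\mb I\otimes\mb\pi_R$, so the gap is at least $g$. The state $\mb\rho$ has rank $2^p$, so each $\mc A_s(\mb\rho)$ has rank at most $2^{p+n-m}$. The target $\mb\pi_m\otimes\mb\rho_R$ is maximally mixed in dimension $2^{m+n-p}$. If $m>p$, the target assigns weight at most $4^{p-m}\le\frac14$ to the support of $\mc A_s(\mb\rho)$. The distance between the two states is then at least $\frac32$ for every $s$, which contradicts (\ref{eq:goal}).
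\end{proof}

\end{document}
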